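# Deterministic Maximal Independent Set and Maximal Matching in O(log log n) Massively Parallel Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic $O(\log\log n)$-round algorithms for maximal independent set (MIS) and maximal matching in the Congested Clique, and in massively parallel computation (MPC) with $O(n)$ words per machine and linear total memory. The best previous deterministic bound for general graphs was $O(\log n)$. The new bound equals the best known randomized bound. With $n^{1+\varepsilon}$ words per machine, we obtain $O(1)$ rounds.

## 1. Introduction

### Previous results

Consider a graph with $n$ vertices, $m_0$ edges and maximum degree $\Delta$. With randomization, $O(\log\log\Delta)$ rounds suffice in the Congested Clique and in near-linear-memory MPC, both for MIS [GGKMR] and for maximal matching [BHH]. Faster randomized algorithms are known for special graph families [CEFH].

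The known deterministic algorithms are exponentially slower.

- Censor-Hillel, Parter and Schwartzman [CPS] solve MIS in $O(\log\Delta\log n)$ Congested Clique rounds.
- Czumaj, Davies and Parter [CDP1] solve both problems in $O(\log\Delta)$ Congested Clique rounds. They also obtain $O(\log\Delta+\log\log n)$ MPC rounds, even with sublinear local memory. The additive term was later reduced [CDP3].
- Fischer, Giliberti and Grunau [FGG] obtain $O(\log a+\log\log n)$ MPC rounds for graphs of arboricity $a$.

None of these bounds is $o(\log n)$ on general graphs. Giliberti and Parsaeian [GP] name sublogarithmic deterministic MIS in linear-memory MPC as a key challenge. Pai and Pemmaraju [PP] ask whether deterministic MIS takes $O(1)$ rounds with superlinear memory. In June 2026, Cho, Dory, Maus and de Vos [CDMV] still list both problems among those with a gap between deterministic and randomized complexity.

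### New results

**Theorem 1.** An MIS and a maximal matching can be computed deterministically in

1. $O(\log\log n)$ MPC rounds, with $O(n)$ words per machine and $O(m_0+n)$ words in total;
2. $O(1+\log(1/\varepsilon))$ MPC rounds on $O(1+m_0/n)$ machines of $O(n^{1+\varepsilon})$ words each, for every fixed $\varepsilon\in(0,1)$;
3. $O(\log\log\Delta)$ Congested Clique rounds, where $\Delta\ge4$ bounds the maximum degree.

The same bounds follow for 2-approximate vertex cover.

**Local computation.** As is standard in the Congested Clique, and as in the MPC model of [FHO], computation between rounds is unrestricted in time and scratch space. Our matching algorithm is explicit and takes polynomial local time.

Our MIS algorithm uses tables of polynomial size that depend only on $n$ and work for all graphs. Given the tables, it takes polynomial local time. Each machine can find them by exhaustive search without communication, so the algorithm is uniform and deterministic. We do not know how to construct the tables in polynomial time.

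### Approach

We start from the scheme that Fischer, Horowitz and Oshman [FHO] use for randomized algorithms in heterogeneous MPC. One machine computes a partial solution on a sparse sample. The solution is encoded in vertex labels, and the machines holding the edges use the labels to find what remains. As in their MST algorithm, the memory freed in one phase pays for a stronger next phase.

We run this scheme on a *fixed family* of samples in parallel, and use the labels to identify the best partial solution. Memory allows each edge to occur in only a few samples. The main problem is to prove that such a small family contains a good sample for every graph.

For MIS, we make all machines select their solutions from one small common set $R$. The effect of all these solutions is then determined by the solutions themselves and the neighborhoods of the vertices of $R$. This description is much shorter than the graph, and is short enough for a union bound. Consequently, progress inside the samples implies progress in the whole graph, on average over the samples. Progress inside the samples is a sum of locally computable terms, so $R$ can be chosen by conditional expectations.

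For matching, the samples come from an extractor, and linear programming duality shows that local solutions make global progress.

We also use several ideas from elsewhere. A union bound over short sketches of the input appears in Grossman and Moshkovitz [GM], and fixed seed tables go back to Adleman [Adl]. The sparsifying effect of greedy MIS on a sample is used in [ACGMW, GGKMR]. Vertex partitioning for matching is due to [CLMMOS].

## 2. Preliminaries

Logarithms are base 2, a word has $O(\log n)$ bits, and $n$ is sufficiently large. Unless stated otherwise, a machine stores, sends and receives $O(n)$ words per round.

Sorting, prefix sums and summation by key take $O(1)$ deterministic rounds on $n^{O(1)}$ records [Goo, GSZ]. Hence so do copying and routing records within the memory bounds, and broadcasting $O(n)$ words. A *task* is a computation with $O(n)$ words of input and output, assigned to one machine. The Congested Clique simulates $O(n)$ machines with constant overhead [Len, BDH].

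A *partial solution* is an independent set $I$, which *removes* its closed neighborhood $N[I]$, or a matching, which removes its endpoints. It *leaves* the edges with no removed endpoint. A partial solution together with a maximal solution of the remaining graph is a maximal solution.

Throughout, $G$ is the current graph, $m$ is its number of edges, and
$$D=m/n.$$
We keep the vertex set $[n]$, recording removed vertices and treating them as isolated. Until the final step, partial solutions use only non-isolated vertices. We may assume that each adjacency list is on one machine and that all machines know all degrees $d(v)$.

Order the vertices by non-increasing degree, breaking ties by name. The words *earlier* and *later* refer to this order. For a graph $F$, let $e_F(S)$ be the number of its edges inside $S$.

**Lemma 2 (conditional expectations).** Let $\Sigma$ be a known list of $n^{O(1)}$ seeds. Suppose each machine $a$ can evaluate an integer function $f_a$ on $\Sigma$, with $|f_a|\le n^{O(1)}$. In $O(1)$ rounds we can find a seed at which $\sum_a f_a$ is at most its average over $\Sigma$.

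*Proof.* Split the list into at most $n$ nearly equal parts. Each machine sums its function over each part. Add these sums across machines, keep a part of smallest average, and repeat $O(1)$ times. ∎

**Lemma 3 (comparing solutions through labels).** Suppose every vertex has a label and every candidate partial solution has a nonempty record, each of $O(n)$ words. Suppose a vertex's label and a candidate's record determine whether the candidate removes the vertex. Let the labels total $O(\alpha n)$ words and the records total $O(\beta n)$ words, where $\alpha,\beta\ge1$. Then $O((\alpha^2+D)\beta)$ machines can find a candidate that leaves the fewest edges in $O(1)$ rounds.

*Proof.* Pack the labels into $O(\alpha)$ blocks and the records into $O(\beta)$ groups, each of $O(n)$ words. Sort the edges by the pair of blocks containing their endpoints. Cut each resulting class into pieces of at most $n$ edges, giving $O(\alpha^2+D)$ pieces.

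For each piece and group, one task receives the piece, its two blocks and the group. It counts the edges of the piece left by each candidate in the group. Sum the counts by candidate and take the minimum. ∎

The next lemma is the standard derandomized Luby step [Lub, ABI]; see also [CDP1, FGG]. We include a proof to verify the memory bound.

**Lemma 4.** For either problem, a partial solution leaving at most $(1-1/288)m$ edges can be found in $O(1)$ rounds with $O(m+n)$ total memory.

*Proof.* All marks below are pairwise independent and are generated from an $O(\log n)$-bit seed.

*Independent set.* Mark each non-isolated vertex $x$ with a probability $p_x\in(1/(8d(x)),1/(4d(x))]$ that is a power of two. Let $\xi_x$ be the indicator of the mark. Select the marked vertices that have no marked earlier neighbor.

Call a non-isolated vertex $y$ *good* if at least $d(y)/3$ of its neighbors are later. Counting each edge at its earlier endpoint gives $\sum_{y\text{ good}}d(y)\ge m/3$. Each good $y$ has a set $S_y$ of later neighbors with $\sigma_y:=\sum_{x\in S_y}p_x\in[1/24,1/4]$. Define
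$$\Phi_y=\sum_{x\in S_y}\xi_x-\sum_{\{x,x'\}\subseteq S_y}\xi_x\xi_{x'}-\sum_{x\in S_y}\ \sum_{w\text{ earlier neighbor of }x}\xi_x\xi_w .$$
Always $\Phi_y\le1$, and $\Phi_y\le0$ if no vertex of $S_y$ is selected. Also $\mathbb E\Phi_y\ge\sigma_y-\sigma_y^2/2-\sigma_y/4\ge1/48$.

Thus $\frac12\sum_{y\text{ good}}d(y)\Phi_y$ is a lower bound on the number of deleted edges, and its mean is at least $m/288$. The first two sums in $\Phi_y$ are evaluated at $y$'s machine. The third is evaluated at $x$'s machine, after computing the coefficient $\sum_{y:x\in S_y}d(y)$. Apply Lemma 2 to the negated bound.

*Matching.* Let $d_e$ be the larger endpoint degree of $e$. Mark $e$ with a power-of-two probability in $(1/(8d_e),1/(4d_e)]$, and select the marked edges that have no adjacent marked edge. The number of deleted edges is at least
$$\tfrac12\sum_e d_e\,\xi_e\Big(1-\sum_{f\text{ adjacent to }e}\xi_f\Big).$$
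The inner sum has mean at most $1/2$, so this expression has mean at least $m/32$. Each quadratic term is known at the common endpoint of its two edges. Apply Lemma 2 again. ∎

## 3. Reduction to one phase

Sections 4 and 5 prove the following statement for the two problems.

**Proposition 5.** There is a constant $c\in(0,1/30]$ with the following property. For every integer $k$ with $\log^4n\le k\le D^c$, a partial solution leaving $O(m/\sqrt k)$ edges can be found deterministically in $O(1)$ rounds on $O(k^{1/c}D)$ machines.

Since $n$ is large, such a *phase* leaves at most $m/k^{1/3}$ edges.

*Proof of Theorem 1, parts 1 and 2.* Let $W=m_0+n$ and $K=W/m$. We have $\Theta(W/n)=\Theta(KD)$ machines. As edges disappear, $K$ increases and $D$ decreases. Put $B=(2\log^4n)^{1/c}$ and repeat the following.

- If $m\le n$, finish on one machine.
- Otherwise, if $\min(K,D)<B$, apply Lemma 4.
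- Otherwise, run a phase with $k=\lfloor\min(K,D)^c\rfloor$. There are enough machines because $k^{1/c}\le K$.

Lemma 4 is applied $O(\log B)$ times with $K<B$, and $O(\log B)$ times with $D<B$. This takes $O(\log\log n)$ rounds.

A phase divides $m$ by at least $\min(K,D)^{c/6}$. If $K\le D$, it multiplies $\log K$ by at least $1+c/6$. If $D<K$, it multiplies $\log D$ by at most $1-c/6$. Before each phase, $1\le\log\min(K,D)\le\log n$. Hence there are $O(\log\log n)$ phases of each kind. This proves part 1.

For part 2, let each machine simulate $\lceil n^\varepsilon\rceil$ linear-memory machines. Take $W=n^\varepsilon(m_0+n)$, and finish on one machine once $m\le n^{1+\varepsilon}$. Until then, $\min(K,D)\ge n^\varepsilon\ge B$. So Lemma 4 is never used, and there are $O(1+\log(1/\varepsilon))$ phases. ∎

## 4. A phase for independent set

Set
$$t=\lceil\sqrt{kD}\rceil,\qquad \lambda=k^8,\qquad r=\lambda t^2 .$$
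Since $k\le D^{1/30}$,
$$kD\le t^2\le4kD,\qquad \lambda t\le D/k,\qquad r\le n^2. \tag{1}$$

### 4.1 A fixed family of samples

Let $\Omega=[n]\cup[n]^2$. A *description* is a triple $(J,P,Q)$ with $J\subseteq[r]$, $P\subseteq[r]\times\Omega$ and $Q\subseteq\Omega\times\Omega$. Its *size* is $|J|+|P|+|Q|$. For each $i\in J$ it defines the set
$$B_i=\{u\in\Omega:\text{ there is no }w\text{ with }(i,w)\in P\text{ and }(w,u)\in Q\}.$$
One should read $(i,w)\in P$ as "task $i$ selects $w$", and $(w,u)\in Q$ as "selecting $w$ eliminates $u$".

**Lemma 6.** There are sets $Z_1,\dots,Z_r\subseteq\Omega$ with the following properties.

**(a)** Every element lies in at most $2\lambda t$ of the sets. Every two distinct elements lie together in at most $2\lambda$ of them.

**(b)** For every graph $F$ on $\Omega$ with $f\ge1$ edges and maximum degree at most $t$, and every description of size at most $k^4f$,
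$$\frac1r\sum_{i\in J}e_F(B_i)\le\frac1\lambda\sum_{i\in J}e_F(B_i\cap Z_i)+\frac fk .$$

*Proof.* Put each element in each set independently with probability $1/t$. The two counts in (a) have means $\lambda t$ and $\lambda$. By the Chernoff bound, (a) fails with probability at most $n^{O(1)}e^{-\lambda/3}$.

For (b) we use Janson's inequality [JLR, Theorem 2.14]. Let $T$ count the members of a fixed set family that are contained in a random set with independently chosen elements. Let $\mu=\mathbb ET$. Let $\Lambda$ be the sum, over ordered pairs of intersecting members (equal pairs included), of the probability that both are contained. Then
$$\Pr[T\le\mu-s]\le\exp(-s^2/(2\Lambda))\qquad\text{for }0\le s\le\mu .$$

Fix $F$ and a description, and put $T=\sum_{i\in J}e_F(B_i\cap Z_i)$. The ground set is $[r]\times\Omega$. The members are the sets $\{(i,u),(i,v)\}$, where $i\in J$ and $uv$ is an edge of $F$ inside $B_i$. Thus
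$$\mu=t^{-2}\sum_{i\in J}e_F(B_i)\le\lambda f .$$
Each member intersects at most $2t$ others, and each such pair has joint probability $t^{-3}$. Therefore $\Lambda\le3\mu\le3\lambda f$.

A violation of (b) means $T<\mu-\lambda f/k$. Its probability is at most
$$\exp\big(-\lambda f/(6k^2)\big)=\exp(-k^6f/6).$$
For a given $f$, there are only $\exp(O(k^4f\log n))$ choices of the graph and the description. Since $k\ge\log^4n$, a union bound over these choices and over all $f\ge1$ gives failure probability $o(1)$. ∎

All machines use the lexicographically first such family. It depends only on $(n,m,k)$. Property (b) holds for *all* short descriptions, including those that depend on the sets $Z_i$.

### 4.2 Degree classes and bundles

For a power of two $\delta$, *class $\delta$* consists of the vertices with $\delta\le d(x)<2\delta$. The class and its vertices are *active* if $\delta\ge D/k$. Let $L$ be the number of active classes, so $1\le L\le\log n$. By (1), every active class satisfies $\lambda t\le\delta\le n$.

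Let $E_\delta$ be the set of edges whose later endpoint is in class $\delta$. At most $2m/k$ edges have an inactive later endpoint.

The earlier endpoint of an edge of $E_\delta$ may have degree much larger than $\delta$. We handle this by splitting it. For each vertex $y$ and active class $\delta$, partition the later neighbors of $y$ in class $\delta$ into consecutive sets of size $\delta$, with at most one smaller set. These sets are the *$\delta$-bundles owned by $y$*. Name each bundle by its owner and its first member, so that bundles are distinct elements of $[n]^2\subseteq\Omega$.

There are at most $3m/\delta$ bundles of class $\delta$. Indeed, at most $m/\delta$ are full, and there are at most $2m/\delta$ owners because each owner has degree at least $\delta$.

Let $\Gamma_\delta$ be the bipartite graph joining each $\delta$-bundle to its members. Its edges correspond bijectively to $E_\delta$, and its maximum degree is at most $2\delta$. Let $\Gamma$ be the disjoint union of these graphs over the active classes.

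### 4.3 The candidate solutions

Task $i$ is to receive the edges of $G$ and of $\Gamma$ that lie inside $Z_i$. By Lemma 6(a), this requires at most $4\lambda m$ edge copies in total. Count the load of each task, and run only the set $J$ of tasks with load at most $4n$. At most $\lambda D\le r/k$ tasks are dropped, so $|J|\ge r/2$.

Given a set $R$ of active vertices, let $I_i$ be the greedy independent set of $G[R\cap Z_i]$ in our vertex order. Let $A_i\subseteq\Omega$ consist of

- the vertices that have no earlier neighbor in $I_i$, and
- the bundles that have no member in $I_i$.

Suppose $I_i$ leaves an edge whose later endpoint $x$ is active. Then neither endpoint has a neighbor in $I_i$. So both $x$ and the corresponding bundle belong to $A_i$. Consequently,
$$I_i\text{ leaves at most }e_\Gamma(A_i)+2m/k\text{ edges}. \tag{2}$$

For any given $R$, task $i$ can compute $I_i$ and $e_\Gamma(A_i\cap Z_i)$ without communication. This is because $I_i\subseteq Z_i$, so the task holds every edge of $G$ or $\Gamma$ between $I_i$ and $Z_i$.

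### 4.4 Choosing the common set

Define the following $L+2$ nonnegative costs, where $\delta$ ranges over the active classes:
$$X=\sum_{i\in J}e_\Gamma(A_i\cap Z_i),\qquad Y=\sum_{x\in R}(d(x)+1),$$
$$S_\delta=2\lambda t\,\big|\{x\in R:d(x)\ge\delta\}\big|+\sum_{xy\in E_\delta}|\{x,y\}\cap R| .$$

**Lemma 7.** Put each vertex of each active class $\delta$ in $R$ independently with probability $kt/\delta\le1$. Then
$$\mathbb EX\le6L\lambda m/k,\qquad \mathbb EY\le2ktn,\qquad \mathbb ES_\delta\le6ktm/\delta . \tag{3}$$

*Proof.* Fix $i\in J$ and a $\delta$-bundle $b\in Z_i$. Reveal $R$ in the vertex order. Call a member $x$ of $b$ a *trial* if $x\in Z_i$ and $x$ has no earlier neighbor in $I_i$. Whether $x$ is a trial is determined before its membership in $R$ is revealed. Each trial joins $I_i$ with conditional probability $p=kt/\delta$.

If some trial joins, then $b\notin A_i$, and $b$ contributes no edge to $e_\Gamma(A_i\cap Z_i)$. Otherwise it contributes one edge per trial. Its contribution is therefore at least $s$ with probability at most $(1-p)^s$, and has mean at most $1/p$.

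Summing over bundles and the sets containing them, class $\delta$ contributes at most
$$\frac{3m}{\delta}\cdot2\lambda t\cdot\frac{\delta}{kt}=\frac{6\lambda m}k$$
to $\mathbb EX$.

The bound on $\mathbb EY$ follows from $d(x)+1\le2\delta$ for $x$ in class $\delta$.

Finally, at most $2m/\delta$ vertices have degree at least $\delta$, and each is chosen with probability at most $kt/\delta$. Since $\lambda t\le\delta$,
$$\mathbb ES_\delta\le2\lambda t\cdot\frac{2m}\delta\cdot\frac{kt}\delta+2m\cdot\frac{kt}\delta\le\frac{6ktm}\delta .\qquad∎$$

**Lemma 8.** In $O(1)$ rounds we can deterministically choose $R$ so that
$$X=O(\lambda m\log^2n/k),\qquad Y\le2k^2tn,\qquad S_\delta\le6k^2tm/\delta\ \text{ for all active }\delta. \tag{4}$$

*Proof.* Let $N\in[n,2n)$ be a power of two. A *seed* is a vector $\rho\in[N]^n$. It puts a vertex $x$ of active class $\delta$ in $R$ when $\rho_x\le Nkt/\delta$. A uniform seed gives exactly the distribution in Lemma 7.

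Let $\Psi_G(\rho)$ be the sum of the $L+2$ costs, each divided by its bound in (3). Then $\mathbb E\Psi_G\le L+2$ and $0\le\Psi_G\le n^{O(1)}$.

There are at most $2^{n^2}$ graphs. By Hoeffding's inequality and a union bound, there is a list of $n^{O(1)}$ seeds on which $\Psi_G$ has average at most $L+3$ for every $m$-edge graph $G$ on $[n]$. All machines use the lexicographically first such list. It too depends only on $(n,m,k)$.

The function $\Psi_G$ is a sum of locally computable terms. The tasks evaluate the terms of $X$, and the machines storing $G$ evaluate the other costs. All terms have a common denominator of size $n^{O(1)}$. Lemma 2 therefore finds a seed with $\Psi_G\le L+3$.

Each cost is then at most $L+3$ times its bound in (3). Since $L+3\le\min(k,2\log n)$, this gives (4). ∎

### 4.5 Progress in the samples implies progress in the graph

Fix a set $R$ satisfying (4).

**Lemma 9.** For every active class $\delta$,
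$$\frac1r\sum_{i\in J}e_{\Gamma_\delta}(A_i)\le\frac1\lambda\sum_{i\in J}e_{\Gamma_\delta}(A_i\cap Z_i)+\frac{2m}k .$$

*Proof.* We first give a short description of the sets $A_i$ on the vertices of $\Gamma_\delta$. Let
$$P=\{(i,w):i\in J,\ w\in I_i,\ d(w)\ge\delta\}.$$
Let $Q$ contain

- the pairs $(w,x)$, where $x$ is in class $\delta$ and $w\in R$ is an earlier neighbor of $x$;
- the pairs $(x,b)$, where $b$ is a $\delta$-bundle and $x\in R$ is a member of $b$.

Recall that $I_i\subseteq R\cap Z_i$, and that earlier neighbors of class-$\delta$ vertices have degree at least $\delta$. Hence the sets $B_i$ defined by $(J,P,Q)$ agree with $A_i$ on the vertices of $\Gamma_\delta$.

By Lemma 6(a), $|P|$ is at most the first term of $S_\delta$. The second term equals $|Q|$. Also $|J|\le\lambda t^2\le Dt\le tm/\delta$. By (4), the description has size at most
$$7k^2tm/\delta. \tag{5}$$

For an edge $e$ of $\Gamma_\delta$, define its *error* as
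$$\frac1r\big|\{i\in J:e\subseteq A_i\}\big|-\frac1\lambda\big|\{i\in J:e\subseteq A_i\cap Z_i\}\big| .$$
Call $e$ *bad* if its error exceeds $1/k$.

Suppose there are more than $m/k$ bad edges. By König's edge-coloring theorem, they can be partitioned into $2\delta$ matchings. Let $F$ be the union of the $t$ largest. It has maximum degree at most $t$ and has $f\ge tm/(2k\delta)$ edges.

By (5), our description has size at most $14k^3f\le k^4f$. Lemma 6(b) now says that the errors of the edges of $F$ sum to at most $f/k$. This is a contradiction, since all these edges are bad.

So at most $m/k$ edges are bad, and each has error at most 1. The other edges have total error at most $m/k$. Summing all errors proves the lemma. ∎

Sum Lemma 9 over the active classes. Using $|J|\ge r/2$ and (4), we get
$$\frac1{|J|}\sum_{i\in J}e_\Gamma(A_i)\le2\Big(\frac X\lambda+\frac{2Lm}k\Big)=O\Big(\frac{m\log^2n}k\Big)=O\Big(\frac m{\sqrt k}\Big).$$
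By (2), some candidate $I_i$ leaves $O(m/\sqrt k)$ edges.

### 4.6 Finding a good candidate

Give each vertex $v$ the label $N[v]\cap R$, and give candidate $i$ the record $(i,I_i)$. The candidate removes $v$ exactly when $I_i$ meets the label of $v$.

The labels total $O(Y+n)=O(k^2tn)$ words. Active vertices have degree at least $D/k$, so $|R|\le kY/D\le2k^3tn/D$. By Lemma 6(a) and (1), the records total
$$O(r+\lambda t|R|)=O(k^{12}n)$$
words.

Apply Lemma 3 with $\alpha=k^2t$ and $\beta=k^{12}$. It finds the best candidate in $O(1)$ rounds on $O(k^{17}D)$ machines. The earlier steps used $O(r+\lambda D)=O(k^9D)$ machines. This proves Proposition 5 for independent sets, for every $c\le1/30$. ∎

## 5. A phase for matching

In this section, $t$ is the power of two in $[\sqrt D,2\sqrt D)$. We identify $[t]$ with the bit strings of length $\log t$, and write $\oplus$ for bitwise XOR. Distance between distributions means total variation distance.

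### 5.1 Explicit partitions

We use explicit strong extractors in the following form [GUV]; see also [DR].

> There is a constant $C_0$ such that, for $0<\eta<1/2$ and integers $\nu\ge\kappa\ge C_0\log(\nu/\eta)$, there is a polynomial-time computable function $\mathrm{Ext}:\{0,1\}^\nu\times\{0,1\}^s\to\{0,1\}^{\lfloor2\kappa/3\rfloor}$ with $s\le C_0\log(\nu/\eta)$ and the following property. If $u$ has all point probabilities at most $2^{-\kappa}$, and $\sigma$ is an independent uniform seed, then $(\sigma,\mathrm{Ext}(u,\sigma))$ is within distance $\eta$ of uniform.

Take $\nu=\lceil\log n\rceil$, $\kappa=\lfloor\log(D/k^3)\rfloor$ and $\eta=k^{-3}$. If $c$ is small enough, the hypotheses hold and the output has at least $\log t$ bits. Truncating the output gives an indexed family $\mathcal H$ of at most $k^{4C_0}$ functions $h:[n]\to[t]$ such that:

**(E)** If $u\in[n]$ has all point probabilities at most $k^3/D$, and $h\in\mathcal H$ is independent and uniform, then $(h,h(u))$ is within distance $k^{-3}$ of uniform on $\mathcal H\times[t]$.

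We also take $c\le1/(16C_0)$, which ensures $|\mathcal H|t\le n$.

### 5.2 The algorithm

For an edge $e=uv$, let $w_e=d(u)+d(v)$. Call a pair $\{a,b\}$ *admissible for $h$* if $a\ne b$ and at most $4m/t^2\le4n$ edges join $h^{-1}(a)$ to $h^{-1}(b)$.

For each $h\in\mathcal H$ and each admissible pair, one task receives this bipartite graph and does the following.

1. It finds a fractional matching $x'$ maximizing $\sum_e w_ex'_e$, subject to the additional constraints $x'_e\le tk/w_e$. Write $\ell_v=\sum_{e\ni v}x'_e\le1$.
2. It calls $v$ *full* if $\ell_v\ge1-1/\sqrt k$. It finds a matching that maximizes the sum of $d(v)$ over matched full vertices.

For $j\in[t]$, the admissible pairs with $a\oplus b=j$ are disjoint. Let $E_{h,j}$ be the union of their edge sets, and let $M_{h,j}$ be the union of their matchings. Then $M_{h,j}$ is a matching.

Label each vertex with the list of pairs $(h,j)$ for which it is matched. Lemma 3, with $\alpha=|\mathcal H|t$ and $\beta=1$, finds the best $M_{h,j}$. The whole algorithm uses $O(1)$ rounds, $O(k^{8C_0}D)$ machines and polynomial local time.

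It remains to show that some $M_{h,j}$ leaves $O(m/\sqrt k)$ edges.

### 5.3 Analysis

For the analysis only, consider the following linear program on all of $G$:
$$\max\ \sum_e w_ex_e\quad\text{subject to}\quad\sum_{e\ni v}x_e\le1\ \text{ for all }v,\qquad0\le x_e\le k/w_e .$$
Fix an optimal solution $x$. Its value satisfies $\mathrm{OPT}\le\sum_vd(v)=2m$. By duality, there are $y_v,z_e\ge0$ with
$$y_u+y_v+z_{uv}\ge w_{uv}\ \text{ for all edges }uv,\qquad \sum_vy_v+\sum_e\frac{kz_e}{w_e}=\mathrm{OPT}. \tag{6}$$

Let $\mathrm{val}(h,j)$ be the total value found in Step 1 by the tasks belonging to $(h,j)$. Expectations below are over independent uniform $h$ and $j$.

**Lemma 10.** $\mathbb E\,\mathrm{val}(h,j)\ge\mathrm{OPT}-15m/k$.

*Proof.* Call $v$ *low* if $d(v)<D/k^2$. Let $(v,u)$ be uniform among the $2m$ oriented edges, and let $a\in[t]$ be independent and uniform. Then $\Pr[v\text{ is low}]\le1/(2k^2)$.

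Given a vertex $v$ that is not low, (E) applies to its uniform neighbor $u$. Therefore
$$(h,v,h(u))\text{ is within distance }k^{-2}\text{ of }(h,v,a). \tag{7}$$
The point probabilities of $v$ are at most $1/(2D)$, so (E) also applies to $v$. Hence $(h,h(v),h(u))$ is within distance $2k^{-2}$ of uniform.

It follows that $\Pr[h(v)=h(u)]\le1/t+2k^{-2}\le3k^{-2}$. A triple $(h,a,b)$ with $a\ne b$ and $\{a,b\}$ inadmissible has more than twice its uniform probability. Such triples therefore have total probability at most $4k^{-2}$. Thus
$$\Pr[\{h(v),h(u)\}\text{ is inadmissible}]\le7k^{-2}. \tag{8}$$

Call $(h,v,a)$ *crowded* if $v$ is low or
$$t\sum_{u\in N(v):\,h(u)=a}x_{uv}>1+1/k .$$
Fix a vertex $v$ that is not low. The numbers $x_{uv}$ sum to at most 1, and each is at most $k^3/D$. Since $nk^3/D\ge1$, we can increase them to a probability distribution on $[n]$ whose point probabilities are still at most $k^3/D$.

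For $u$ drawn from this distribution, $(h,h(u))$ gives each pair $(h,a)$ that is crowded for $v$ at least $1+1/k$ times its uniform probability. By (E), these pairs have uniform measure at most $k\cdot k^{-3}=k^{-2}$. Adding the low vertices and applying (7), a random oriented edge satisfies
$$\Pr[(h,v,h(u))\text{ is crowded}]\le3k^{-2}. \tag{9}$$

Call an edge $uv$ *lost* under $h$ if its pair of parts is inadmissible, or if $(h,v,h(u))$ or $(h,u,h(v))$ is crowded. By (8) and (9), the expected number of lost edges is at most $13m/k^2$.

Assign $tx_e/(1+1/k)$ to each edge of $E_{h,j}$ that is not lost, and zero to the others. This is feasible for Step 1. The edge caps clearly hold. All edges of $E_{h,j}$ at $v$ lead to the part $h(v)\oplus j$, and they are all lost if that part is crowded for $v$. So the vertex constraints hold too.

Each edge that is not lost belongs to $E_{h,j}$ for exactly one $j$. Since $w_ex_e\le k$ and $\mathrm{OPT}\le2m$,
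$$\mathbb E\,\mathrm{val}(h,j)\ge\frac{\mathrm{OPT}-13m/k}{1+1/k}\ge\mathrm{OPT}-\frac{15m}k .\qquad∎$$

For a fixed $(h,j)$, let $\ell_v$ be the load from Step 1, with $\ell_v=0$ if $v$ belongs to no task. By (6) and the edge caps,
$$\mathrm{val}(h,j)\le\sum_vy_v\ell_v+t\sum_{e\in E_{h,j}}\frac{kz_e}{w_e}.$$
Every edge belongs to $E_{h,j}$ with probability at most $1/t$. Taking expectations and using (6) again gives
$$\mathbb E\,\mathrm{val}(h,j)\le\mathrm{OPT}-\mathbb E\sum_vy_v(1-\ell_v).$$
By Lemma 10, some $(h,j)$ satisfies
$$\sum_vy_v(1-\ell_v)\le15m/k. \tag{10}$$

Fix this pair, and let $C=\{v:y_v\ge d(v)/2\}$. Every edge left by $M_{h,j}$ is of one of three types.

- **It has no endpoint in $C$.** Then $z_e>w_e/2$, so it contributes more than $k/2$ to the dual value in (6). There are at most $4m/k$ such edges.
- **It has an endpoint in $C$ that is not full.** Such a vertex satisfies $y_v(1-\ell_v)\ge d(v)/(2\sqrt k)$. By (10), these vertices have total degree at most $30m/\sqrt k$.
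- **It has an unmatched full endpoint.** A fractional matching in a bipartite graph is a convex combination of matchings. So Step 2 leaves unmatched full vertices of total degree at most $\sum_{v\text{ full}}d(v)(1-\ell_v)\le2m/\sqrt k$.

Hence $M_{h,j}$ leaves at most $36m/\sqrt k$ edges. This completes the proof of Proposition 5. ∎

## 6. The Congested Clique

*Proof of Theorem 1, part 3.* Part 1 uses $O(n)$ machines, so it runs in $O(\log\log n)$ Congested Clique rounds. This is $O(\log\log\Delta)$ when $\log\Delta\ge(\log n)^{1/3}$.

For smaller $\Delta$ we use the stage-compression idea of [CDP1]. Each vertex learns its two-hop neighborhood. We then color $G^2$ with $\Delta^2+1$ colors, using the deterministic $O(1)$-round algorithm of [CDP2], which colors any graph of maximum degree $d$ with $d+1$ colors.

The proof of Lemma 4 uses independence only between vertices at distance at most two, or between adjacent edges. So we may hash a vertex by its color, and an edge by its pair of colors. One step then needs a seed of only $O(\log\Delta)$ bits. Given the seed, its outcome at a vertex depends on a constant-radius neighborhood.

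By that proof, some sequence of $O(\log\Delta)$ seeds leaves at most $n$ edges. There are $2^{O(\log^2\Delta)}=n^{o(1)}$ sequences, and balls of radius $O(\log\Delta)$ also have size $n^{o(1)}$. Each vertex collects its ball by repeated doubling, in $O(\log\log\Delta)$ rounds, and computes its remaining degree under every sequence. We sum these degrees, apply the best sequence, and finish at one vertex. ∎

## References

- **[ABI]** N. Alon, L. Babai, A. Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. *J. Algorithms*, 1986.
- **[ACGMW]** K. J. Ahn, G. Cormode, S. Guha, A. McGregor, A. Wirth. Correlation clustering in data streams. ICML 2015.
- **[Adl]** L. Adleman. Two theorems on random polynomial time. FOCS 1978.
- **[BDH]** S. Behnezhad, M. Derakhshan, M. Hajiaghayi. Brief announcement: Semi-MapReduce meets Congested Clique. 2018.
- **[BHH]** S. Behnezhad, M. Hajiaghayi, D. G. Harris. Exponentially faster massively parallel maximal matching. arXiv:1901.03744.
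- **[CDMV]** K. Cho, M. Dory, Y. Maus, T. de Vos. Deterministic distance approximation in MPC via improved hitting sets. arXiv:2606.03674.
- **[CDP1]** A. Czumaj, P. Davies, M. Parter. Graph sparsification for derandomizing massively parallel computation with low space. arXiv:1912.05390.
- **[CDP2]** A. Czumaj, P. Davies, M. Parter. Simple, deterministic, constant-round coloring in the Congested Clique. PODC 2020.
- **[CDP3]** A. Czumaj, P. Davies, M. Parter. Component stability in low-space massively parallel computation. arXiv:2106.01880.
- **[CEFH]** K. Censor-Hillel, T. Even, M. Flin, M. M. Halldórsson. When MIS and maximal matching are easy in the Congested Clique. arXiv:2502.21031.
- **[CLMMOS]** A. Czumaj, J. Łącki, A. Mądry, S. Mitrović, K. Onak, P. Sankowski. Round compression for parallel matching algorithms. STOC 2018.
- **[CPS]** K. Censor-Hillel, M. Parter, G. Schwartzman. Derandomizing local distributed algorithms under bandwidth restrictions. DISC 2017.
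- **[DR]** D. Doron, J. Ribeiro. Nearly-linear time seeded extractors with short seeds. ECCC TR24-176.
- **[FGG]** M. Fischer, J. Giliberti, C. Grunau. Deterministic massively parallel symmetry breaking for sparse graphs. arXiv:2301.11205.
- **[FHO]** O. Fischer, A. Horowitz, R. Oshman. Massively parallel computation in a heterogeneous regime. arXiv:2302.14692.
- **[GGKMR]** M. Ghaffari, T. Gouleakis, C. Konrad, S. Mitrović, R. Rubinfeld. Improved massively parallel computation algorithms for MIS, matching, and vertex cover. arXiv:1802.08237.
- **[GM]** O. Grossman, D. Moshkovitz. Amplification and derandomization without slowdown. arXiv:1509.08123.
- **[Goo]** M. T. Goodrich. Communication-efficient parallel sorting. *SIAM J. Comput.*, 1999.
- **[GP]** J. Giliberti, Z. Parsaeian. Massively parallel ruling set made deterministic. arXiv:2406.12727.
- **[GSZ]** M. T. Goodrich, N. Sitchinava, Q. Zhang. Sorting, searching, and simulation in the MapReduce framework. ISAAC 2011.
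- **[GUV]** V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *J. ACM*, 2009.
- **[JLR]** S. Janson, T. Łuczak, A. Ruciński. *Random Graphs*. Wiley, 2000.
- **[Len]** C. Lenzen. Optimal deterministic routing and sorting on the Congested Clique. PODC 2013.
- **[Lub]** M. Luby. A simple parallel algorithm for the maximal independent set problem. *SIAM J. Comput.*, 1986.
- **[PP]** S. Pai, S. V. Pemmaraju. Deterministic massively parallel algorithms for ruling sets. arXiv:2205.12686.
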